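\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\rho}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}

\begin{document}

\title{The exceptional set of the Goldbach problem in a number field}
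\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be any number field. We show that, up to units, only $O(X^{7/8})$ even integers of $K$ of norm at most $X$ fail to be a sum of two prime elements. The position of the summands may be prescribed at every infinite place.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a number field of degree $n$ with ring of integers $\OO$, and let $K_\infty=K\otimes\R$. A nonzero element of $\OO$ is \emph{even} if it lies in every prime ideal of norm $2$, and \emph{prime} if it generates a prime ideal. Goldbach's conjecture for $K$ predicts that an even $\nu$ of large norm is a sum of two primes. It is usually posed with a condition at infinity. Mitsui \cite{Mitsui} works with totally positive numbers, and in $\Q(i)$ Holben and Jordan \cite{HJ} ask that both primes make a small angle with $\nu$. To cover such conditions, fix a nonempty open set $U\subset K_\infty$ and put
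\[
 E_{K,U}(X)=\#\left\{(\nu):\
 \begin{gathered}\nu\text{ even},\ \N\nu\leq X,\\
 \nu\neq\pi+\pi'\text{ for all primes }\pi,\pi'\text{ with }\pi/\nu\in U
 \end{gathered}\right\}.
\]
Here $\N$ is the absolute norm. The condition depends only on the ideal $(\nu)$.

For the classical problem over $\Q$, Montgomery and Vaughan \cite{MV} bounded the exceptional set by $X^{1-\delta}$. The exponent was reduced to $0.879$ by Lu \cite{Lu}, to $0.72$ by Pintz \cite{PintzII} and to $0.7$ by Zhao \cite{ZhaoG}. Using the zero-free half-plane of \cite{OpenAI}, Pintz and Alth\"ofer \cite{PA} reached $7/12+\eps$, and Li and Liu \cite{LiLiu} reached $1/2+\eps$.

In a general field, Mitsui \cite{Mitsui} proved that almost all totally positive even integers are sums of two totally positive primes. Giannitsi, Krause, Lacey, Mousavi and Rahimi \cite{GKLMR} proved a density theorem of this kind in sectors of $\Q(i)$. These arguments rest on theorems of Siegel--Walfisz type and save powers of $\log X$. We know of no earlier power saving for any $K\neq\Q$. We obtain one for every $K$, with an exponent that does not depend on the degree.

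\begin{theorem}\label{thm:main}
For every number field $K$ and every nonempty open $U\subset K_\infty$,
\[
 E_{K,U}(X)=O_{K,U}(X^{7/8}).
\]
\end{theorem}

The theorem is unconditional, but the constant is ineffective because we use Siegel's theorem. An ideal of norm about $2^{-j}X$ has $O((j+1)^{n-1})$ generators whose conjugates are all at most $X^{1/n}$ in modulus, so the same bound holds for the exceptional elements of that box. Taking $U$ near $1/2$ gives the problems of Mitsui and of Holben and Jordan. Taking $U$ near $2$ gives differences of totally positive primes.

The proof follows the plan of Pintz \cite{PintzI,PintzII}: the zeros close to $1$ are kept in the major arc formula, and for a given $\nu$ only characters whose conductor nearly divides $\nu$ matter. As in Zhao \cite{ZhaoS}, we first reduce to $X^{O(\delta)}$ zeros and then complete their singular series outside a small set. Merikoski \cite{Merikoski} used a formula of a similar type over $\Q(i)$ for a different problem.

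Two points are particular to number fields. First, the major arcs involve Hecke characters of infinite order, which are not covered by the zero-free half-planes of \cite{OpenAI,Liu}. We cut out the arcs by a product over the places, which matches the analytic conductor and loses nothing as $n$ grows. Secondly, the numerical estimates for zeros in \cite{HB,PintzII,ZhaoG} concern Dirichlet $L$-functions and use Burgess's bound. We prove substitutes that need only the functional equation.

We now fix the notation. For $v\mid\infty$ let $d_v=[K_v:\R]$, and for $x\in K_\infty$ let $\|x\|=\max|x_v|$, $\N x=\prod|x_v|^{d_v}$ and $e(x)=\exp(2\pi i\operatorname{Tr}x)$. Choose $\xi\in U$ with all $\xi_v\neq0,1$, and a real $A_0\geq2$ so large that all coordinates of $A_0\xi$ and $A_0(1-\xi)$ have modulus at least $2$. Let $w_1,w_2\geq0$ be products of smooth functions on the $K_v$, positive exactly on the open $\|\cdot\|$-balls of radius $r_0\leq1/2$ about these two points. Let $y\in K_\infty$ satisfy $\N y=X$ and $|y_v|\asymp X^{1/n}$. Put
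\[
 \cB=\{\nu\in\OO:\|\nu/y-A_0\|\leq r_0\},\qquad
 R(\nu)=\sum_{a+b=\nu}\Lambda(a)\Lambda(b)w_1(a/y)w_2(b/y),
\]
where $\Lambda(a)$ is the von Mangoldt function of the ideal $(a)$. We take $r_0$ so small that $a/\nu\in U$ whenever $\nu\in\cB$ and $w_1(a/y)\neq0$. For even $\nu\in\cB$ we have
\[
 I(\nu):=(w_1*w_2)(\nu/y)\gg1,\qquad \fS(\nu):=\prod_\fp\sigma_\fp(\nu)\gg1,
\]
where $\sigma_\fp(\nu)=1+(\N\fp-1)^{-1}$ if $\fp\mid\nu$ and $\sigma_\fp(\nu)=1-(\N\fp-1)^{-2}$ otherwise.

A \emph{character} $\chi$ is a unitary character of the id\`ele class group. It has a conductor $\ff=\ff_\chi$, and restrictions $\chi_f$ to $\widehat\OO^\times$ and $\chi_\infty=\prod\chi_v$ to $K_\infty^\times$. The symbols $\chi(\fa)$ and $L(s,\chi)$ always refer to the primitive character. We write $\N^{it}$ for the character $\fa\mapsto\N\fa^{it}$. Near $x=1$ we have $\chi_v(x)=\exp(i\Re(\tau_v\log x))$ with $\tau_v\in K_v$. Put
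\[
 T_v(\chi)=1+|\tau_v|,\qquad C_\infty(\chi)=\prod_vT_v(\chi)^{d_v},\qquad
 C(\chi)=\N\ff_\chi\,C_\infty(\chi),
\]
so that $C(\chi\chi')\leq C(\chi)C(\chi')$.

A \emph{zero} is a pair $\rho=(\chi,\beta)$ with $0<\beta<1$ and $L(\beta,\chi)=0$, counted with multiplicity. This includes all nontrivial zeros, since $L(\beta+it,\chi)=L(\beta,\chi\N^{-it})$. The pole of $\zeta_K$ is denoted by $\rho_0=(1,1)$. We put $\epsilon_{\rho_0}=1$, and $\epsilon_\rho=-1$ for a zero. The circle method gives the following formula.

\begin{theorem}\label{thm:formula}
Fix $0<\delta<1/200$, let $X$ be large, and let $\cZ$ be the multiset of zeros with $C(\chi)\leq X^{1/7}$ and $\beta>1-\delta$. Then $|\cZ|\leq X^\delta$, and for all but $O(X^{7/8})$ even $\nu\in\cB$,
\begin{equation}\label{eq:formula}
 \frac{R(\nu)}{c_K^2X\fS(\nu)I(\nu)}
 =\sum_{\rho,\rho'\in\cZ\cup\{\rho_0\}}
 \epsilon_\rho\epsilon_{\rho'}D_\nu(\rho,\rho')X^{\beta+\beta'-2}+O(X^{-\delta/8}).
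\end{equation}
Here $c_K>0$ depends only on $K$, and the coefficients, defined in \eqref{eq:D}, satisfy $|D_\nu(\rho,\rho')|\leq D_\nu(\rho_0,\rho_0)=1$.
\end{theorem}

It remains to show that the zeros cannot cancel the term $1$. Put
\[
 Q=X^{1/8},\qquad \LL=\log Q,\qquad \lambda=(1-\beta)\LL,
\]
so that $X^{\beta-1}=e^{-8\lambda}$. Given $\omega>0$, call a multiset $\cA$ of zeros \emph{admissible} if $|\cA|\leq Q^\omega$ and, for all $\rho,\rho'\in\cA$,
\[
 \beta\geq1-\omega,\qquad C_\infty(\chi)\leq Q^\omega,\qquad
 C(\chi)\leq Q^{1+\omega},\qquad C(\chi\bar\chi')\leq Q^{1+\omega}.
\]
For most $\nu$ the zeros that matter in \eqref{eq:formula} form an admissible multiset, and their pairs contribute at most
\[
 \Sigma(\cA)=\sum_{\substack{\rho,\rho'\in\cA\\ C(\chi\chi')\leq Q^\omega}}e^{-8(\lambda+\lambda')}.
\]
In the next two theorems $\omega$ is small in terms of $K$, $X$ is large in terms of $K$ and $\omega$, and the implied constants are absolute.

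\begin{theorem}[The exceptional-zero case]\label{thm:siegel}
Let $\cA$ be admissible and stable under $\chi\mapsto\bar\chi$. If $\lambda_1:=\min_{\cA}\lambda<1/10$, then
\[
 \Sigma(\cA)\leq1-2\lambda_1,\qquad \sum_{\rho\in\cA}\lambda e^{-8\lambda}\ll\lambda_1.
\]
\end{theorem}

\begin{theorem}\label{thm:regular}
Let $\cA$ be admissible, with $\lambda\geq1/10$ for every member. Then
\[
 \Sigma(\cA)\leq0.96,\qquad \sum_{\rho\in\cA}\lambda e^{-8\lambda}\ll1.
\]
\end{theorem}

Section 2 sets up the circle method. Section 3 completes the singular series and shows which pairs of zeros matter. Section 4 contains the estimates for zeros, and Section 5 deduces the four theorems. Implied constants may depend on $K$, on the weights, on an arbitrarily small $\eps$ and on an arbitrarily large $A$.

\textbf{AI Disclosure:} This paper, including its proofs, was written by an AI system.

\section{Set-up of the circle method}

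We use the following standard facts; see \cite[Chapter 5]{IK}. The function $L(s,\chi)$ is entire unless $\chi=\N^{it}$, in which case it has a simple pole at $1+it$, with residue $\kappa_K$. Its analytic conductor is $\asymp C(\chi)$. It has $O(\log 2C(\chi))$ nontrivial zeros with $|\Im s|\leq1$, and
\begin{equation}\label{eq:convexity}
 L(\sigma+it,\chi)\ll\bigl(C(\chi)(1+|t|)^n\bigr)^{\max(1/2,\,1/2-\sigma)+\eps}
 \qquad(-A\leq\sigma\leq1/2).
\end{equation}
By the classical zero-free region (\cite[Theorem 5.10]{IK}, \cite{Coleman}) and Siegel's theorem \cite{Fogels}, every zero satisfies
\begin{equation}\label{eq:zerofree}
 1-\beta\gg\begin{cases}
 \N\ff^{-\eps}&\text{if $\chi$ has order $2$},\\
 1/\log 2C(\chi)&\text{otherwise}.
 \end{cases}
\end{equation}

Once $\chi_f$ and the restriction of $\chi_\infty$ to the maximal compact subgroup are fixed, the unit theorem confines $(\Re\tau_v)_v$ to a translate of a fixed lattice plus the line of twists by $\N^{it}$. These data determine $\chi$ up to a class group character. Hence the characters with $\ff\mid\fq$ and $T_v\leq V_v$ for all $v$ are covered by
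\begin{equation}\label{eq:count}
 O\Bigl(\N\fq\prod_vV_v^{d_v}\Bigr)
\end{equation}
segments $\{\chi\N^{it}:|t|\leq1\}$.

Finally, $\chi(\fa)$ is the mean of $\chi$ over the id\`eles that generate $\fa$ and have component $1$ at all places not dividing $\fa$. This holds also when $\chi(\fa)=0$. Therefore
\begin{equation}\label{eq:positive}
 \Bigl|\sum_jc_j\chi_j(\fa)\Bigr|^2\leq\sum_{j,k}c_j\bar c_k\,(\chi_j\bar\chi_k)(\fa).
\end{equation}

Let $\fd$ be the different and $\mathbb T=K_\infty/\fd^{-1}$. We normalize $dx$ so that $\OO$ has covolume $1$, and use the dual measure for frequencies, so that $\mathbb T$ has measure $1$. Write $\widehat W(\eta)=\int W(x)e(\eta x)\,dx$. Then
\[
 R(\nu)=\int_{\mathbb T}S_1(\alpha)S_2(\alpha)e(-\nu\alpha)\,d\alpha,\qquad
 S_j(\alpha)=\sum_{a\in\OO}\Lambda(a)w_j(a/y)e(a\alpha).
\]
We omit the index $j$ in statements that hold for both weights.

The denominator of $\gamma\in K$ is the ideal $\fq_\gamma=\{q\in\OO:q\gamma\in\fd^{-1}\}$. Put $H(\eta)=\prod(1+|\eta_v|)^{d_v}$, and let $\fM(Y)\subset\mathbb T$ consist of the points
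\[
 \alpha=\gamma+\eta/y,\qquad \gamma\in K/\fd^{-1},\quad \eta\in K_\infty,\quad \N\fq_\gamma\,H(\eta)\leq Y.
\]
If $\gamma+\eta/y=\gamma'+\eta'/y$ in $K_\infty$ with $\gamma\neq\gamma'$, then
\[
 X/\N(\fq_\gamma\fq_{\gamma'}\fd)\leq\N(\eta-\eta')\leq H(\eta)H(\eta').
\]
We take
\[
 P=X^{0.14},\qquad P_1=X^{0.45}.
\]
Thus $\gamma$ and $\eta$ are uniquely determined on $\fM(P_1)$. The major arcs are $\fM(P)$.

\subsection{The minor arcs}

\begin{lemma}\label{lem:minor}
If $\alpha\notin\fM(P)$, then $S(\alpha)\ll X^{1+\eps}P^{-1/2}$.
\end{lemma}

\begin{proof}
Consider the lattice
\[
 \Gamma=\{(m,X^{1/n}(m\alpha-l)):m\in\OO,\ l\in\fd^{-1}\}\subset K_\infty^2,
\]
of covolume $\asymp X$. If $z\in\Gamma$ has $m\neq0$, take $\gamma=l/m$ and $\eta=y(m\alpha-l)/m$. Then $\fq_\gamma\mid m$, so $P<\N m\,H(\eta)\ll\|z\|^n$. If $m=0\neq l$, then $\|z\|^n\gg X$.

Since $\Gamma$ is an $\OO$-module, its first $n$ successive minima are all comparable to some $\mu_1$, and its last $n$ to some $\mu_2\geq\mu_1$. We have shown that $\mu_1^n\gg P$, and Minkowski's second theorem gives $(\mu_1\mu_2)^n\asymp X$. So for every $M>0$ there are $O(M/P+M^2/X)$ nonzero $z\in\Gamma$ with $\|z\|^n\leq M$. For $1\ll M\ll X$ put
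\[
 \Delta(m)=\sum_{l\in\fd^{-1}}\bigl(1+(X/M)^{1/n}\|m\alpha-l\|\bigr)^{-3n}.
\]
Splitting $\|z\|$ dyadically, we obtain
\begin{equation}\label{eq:spacing}
 \Delta(0)\ll1,\qquad\sum_{0<\|m\|^n\ll M}\Delta(m)\ll\frac MP+\frac{M^2}X.
\end{equation}

Vaughan's identity for ideals, with both parameters equal to $P$, splits $S(\alpha)$ into $O(\log X)$ sums
\[
 \sum_{M<\N\fa\leq2M}b(\fa)\sum_{a\in\fa}c(a\fa^{-1})w(a/y)e(a\alpha),\qquad b,c\ll X^\eps.
\]
Either $M\leq P^2$ and $c$ is $1$ or $\log\N$, or else $P\ll M\ll X/P$. We may confine $\fa$ to one ideal class. Fix an integral ideal $\fc$ in the inverse class and write $\fa\fc=(m)$ with $|m_v|\asymp M^{1/n}$. Then $a=mk$ with $k\in\fc^{-1}$ and $\|k\|^n\ll X/M$. The dual lattice of $\fc^{-1}$ is contained in $\fd^{-1}$.

In the first case Poisson summation bounds the inner sum by $X^{1+\eps}M^{-1}\Delta(m)$, and \eqref{eq:spacing} gives the total $X^\eps(X/P+M)$. In the second case apply Cauchy's inequality in $k$ and then Poisson summation to $w(mk/y)w(m'k/y)e((m-m')k\alpha)$. The square of the sum is
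\[
 \ll X^\eps\frac{X^2}{M^2}\sum_{m,m'}\Delta(m-m')
 \ll X^{2+\eps}\Bigl(\frac1M+\frac1P+\frac MX\Bigr)\ll\frac{X^{2+\eps}}P.\qedhere
\]
\end{proof}

\subsection{The major arcs}

Define the normalized Gauss sum
\[
 G_\chi(\gamma)=\frac1{\varphi(\mathfrak m)}\sum_{b\in(\OO/\mathfrak m)^\times}\chi_f(b)e(b\gamma),
\]
where $\mathfrak m$ is any common multiple of $\ff$ and $\fq_\gamma$. By the usual local evaluation, it vanishes unless $\fq_\gamma/\ff$ is integral, squarefree and prime to $\ff$, and in that case
\begin{equation}\label{eq:gauss}
 |G_\chi(\gamma)|=\N\ff^{1/2}/\varphi(\fq_\gamma).
\end{equation}
The corresponding object at infinity is the Fourier transform of
\[
 W_{\chi,s}(x)=w(x)\chi_\infty(xy)\N x^{s-1}.
\]
Note that $X^{it}W_{\chi,\sigma+it}=W_{\chi\N^{-it},\sigma}$. Since $\N x\geq1$ on the support of $w$, we have $|W_{\chi,\sigma}|\leq w$ for $\sigma\leq1$.

\begin{lemma}\label{lem:phase}
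For real $|\sigma|\leq2$, $\widehat W_{\chi,\sigma}(\eta)$ is a product over $v\mid\infty$. The factor at $v$ is $O((1+|\eta_v|)^{-d_v/2})$. It is $O((T_v(\chi)+|\eta_v|)^{-A})$ unless $T_v(\chi)\asymp1+|\eta_v|$.
\end{lemma}

\begin{proof}
The gradient of the phase has modulus $|\tau_v/x+2\pi d_v\eta_v|$, so integration by parts gives the second bound. For the first we may assume $T_v\asymp1+|\eta_v|$. Write the squared modulus of the factor as a double integral over $x$ and $x+h$. The phase now has gradient in $x$ of modulus $|\tau_vh|/|x(x+h)|\asymp|\tau_vh|$, and its higher derivatives are $O(|\tau_vh|)$. The double integral is therefore
\[
 \ll\int_{|h|\leq1}(1+|\tau_vh|)^{-3}\,dh\ll T_v^{-d_v}.\qedhere
\]
\end{proof}

For $\rho=(\chi,\beta)$ a zero or the pole, write $W_\rho=W_{\chi,\beta}$, and define on $\fM(P_1)$
\[
 S_\rho(\gamma+\eta/y)=X^\beta G_\chi(\gamma)\widehat W_\rho(\eta).
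\]
By \eqref{eq:gauss}, Lemma \ref{lem:phase} and Plancherel's theorem,
\begin{gather}
 S_\rho(\alpha)\ll X^{\beta+\eps}P^{-1/2}\qquad(\alpha\in\fM(P_1)\setminus\fM(P)),\label{eq:sup}\\
 \int_{\fM(P_1)}|S_\rho|^2\,d\alpha\ll X^{2\beta-1}\sum_{\substack{\N\fq\leq P_1\\ \ff\mid\fq}}\frac{\N\ff}{\varphi(\fq)}\ll X^{2\beta-1+\eps}.\label{eq:L2}
\end{gather}

\begin{lemma}\label{lem:explicit}
There is $c_K>0$ such that, on $\fM(P)$,
\[
 S=c_K\Bigl(S_{\rho_0}-\sum_{C(\chi)\leq X^{1/7}}S_\rho\Bigr)+O(X^{1/4}),
\]
the sum being over zeros.
\end{lemma}

\begin{proof}
Let $\alpha=\gamma+\eta/y$ and $\fq=\fq_\gamma$. The group $(K_\infty^\times\times\widehat\OO^\times)/\OO^\times$ is open in the id\`ele class group. Sum the function
\[
 (x,b)\mapsto w(x/y)e(\eta x/y)\N x^2\,e(b\gamma)
\]
over its translates by $\OO^\times$, extend it by zero, and apply Fourier inversion on the id\`ele class group. Evaluate at the inverse of an id\`ele that generates $\fa$ and is $1$ at the places dividing $\fq\infty$. For $(\fa,\fq)=1$ this gives
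\[
 \sum_{(a)=\fa}w(a/y)e(a\alpha)
 =\frac{c_K}{2\pi i}\sum_\chi G_\chi(\gamma)\int_{(2)}X^s\widehat W_{\chi,s}(\eta)\frac{\chi(\fa)}{\N\fa^s}\,ds.
\]
Here $\chi$ runs over representatives modulo the twists $\N^{it}$, and only $\ff\mid\fq$ contributes. The constant $c_K$ comes from the Haar measure and does not depend on $\alpha$.

Multiply by $\Lambda(\fa)$ and sum. The terms of $S(\alpha)$ not prime to $\fq$ contribute $O(\log^2X)$. On the right we obtain $-L'/L(s,\chi)$ less its Euler factors at $\fq$. Move these factors to $\Re s=1/\log X$, where they are $O(\log^2X)$. Move $-L'/L$ to $\Re s=-1/4$, where the functional equation bounds it by $O(\log 2C(\chi\N^{-i\Im s}))$. The pole and the nontrivial zeros give the terms $S_{\rho_0}$ and $-S_\rho$. There are also at most $n$ trivial zeros on $\Re s=0$ for each $\chi$.

By Lemma \ref{lem:phase} and \eqref{eq:count}, all contributions are negligible except those for which the twisted character has $T_v\leq X^\eps(1+|\eta_v|)$ for every $v$. Such characters have $C\leq PX^{n\eps}\leq X^{1/7}$, and they fill $O(PX^{n\eps})$ segments. Each segment contributes $O(\log^2X)$ through the shifted integrals and the trivial zeros.
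\end{proof}

To discard the zeros far from $1$, a crude form of the Hal\'asz--Montgomery method \cite{Montgomery} is enough.

\begin{lemma}\label{lem:crude}
For $Y\geq2$ and $0\leq\sigma\leq1$, there are $O(Y^{6(1-\sigma)+\eps})$ zeros with $C(\chi)\leq Y$ and $\beta\geq\sigma$.
\end{lemma}

\begin{proof}
By \eqref{eq:count} there are $Y^{O(1)}$ zeros in all. By the local zero count we may assume, losing $Y^{O(\eps)}$, that no character $\chi$ and no quotient $\chi\bar\chi'$ of two of them equals $\N^{it}$ with $|t|\leq Y^\eps$. Let $\psi$ be one of these characters or quotients. Let $k$ be smooth, compactly supported on $[0,\infty)$ and constant near $0$. Moving the contour far to the left and using \eqref{eq:convexity}, we get
\begin{equation}\label{eq:long}
 \sum_\fa\psi(\fa)\N\fa^{-s}k(\N\fa/V)=k(0)L(s,\psi)+O(Y^{-A})
\end{equation}
for $0\leq s\leq1$ and $C(\psi)Y^\eps\leq V\ll Y^4$.

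Put $M=Y^{2+\eps}$ and $Z=Y^{3+2\eps}$. Take $k=1$ on $[0,1]$ with support in $[0,2]$, and let
\[
 b(\fa)=k(\N\fa/Z)\sum_{\fb\mid\fa,\ \N\fb\leq M}\mu(\fb).
\]
At a zero, \eqref{eq:long} gives $\sum b(\fa)\chi(\fa)\N\fa^{-\beta}=O(Y^{-1})$. Now $b(1)=1$, and $b(\fa)=0$ for $1<\N\fa\leq M$. So some block $V<\N\fa\leq2V$ with $M\leq V\leq2Z$ contributes $\gg1/\log Y$. If $J$ zeros share the same block, then for suitable $|c_j|=1$,
\[
 \frac{JV^\sigma}{\log Y}\ll\sum_{V<\N\fa\leq2V}|b(\fa)|\,\Bigl|\sum_jc_j\chi_j(\fa)(\N\fa/V)^{-\beta_j}\Bigr|.
\]
Apply Cauchy's inequality, insert a smooth majorant of the block, and use \eqref{eq:positive}. The off-diagonal terms are negligible by \eqref{eq:long}. The right side is thus $O(V^{1+\eps}J^{1/2})$, whence $J\ll V^{2(1-\sigma)}Y^{O(\eps)}$.
\end{proof}

\section{Properties of the generalized singular series}

Throughout this section $\nu\in\cB$ is even. Each of $\rho=(\chi,\beta)$ and $\rho'=(\chi',\beta')$ is a zero or the pole, with $C(\chi),C(\chi')\leq X^{1/7}$. We write $\fr$ for the least common multiple of $\ff_\chi$ and $\ff_{\chi'}$.

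\subsection{Completing the singular series}

Put
\[
 A_\fq=\sum_{\substack{\gamma\in K/\fd^{-1}\\ \fq_\gamma=\fq}}G_\chi(\gamma)G_{\chi'}(\gamma)e(-\nu\gamma),\qquad
 \fS(\chi,\chi';\nu)=\sum_\fq A_\fq.
\]

\begin{lemma}\label{lem:series}
We have $A_\fq=0$ unless $\fq=\fr\fs$ with $\fs$ squarefree and prime to $\fr$. Moreover
\begin{gather}
 \fS(\chi,\chi';\nu)=A_\fr\prod_{\fp\nmid\fr}\sigma_\fp(\nu),\qquad|\fS(\chi,\chi';\nu)|\leq\fS(\nu),\label{eq:product}\\
 \sum_{\N\fs>X^{1/7}}|A_{\fr\fs}|\ll X^{-1/7+\eps}.\label{eq:tail}
\end{gather}
\end{lemma}

\begin{proof}
The first assertion follows from the vanishing of the Gauss sums. For such $\fs$ the Chinese remainder theorem gives $A_{\fr\fs}=A_\fr\,c_\fs(\nu)/\varphi(\fs)^2$. Here the Ramanujan sum $c_\fs(\nu)$ is multiplicative, with $c_\fp(\nu)=\N\fp-1$ if $\fp\mid\nu$ and $c_\fp(\nu)=-1$ otherwise. This proves the product formula. By orthogonality,
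\[
 A_\fr=\sum_{\fq\mid\fr}A_\fq=\frac{\N\fr}{\varphi(\fr)^2}\sum_{\substack{b,b'\in(\OO/\fr)^\times\\ b+b'=\nu}}\chi_f(b)\chi_f'(b').
\]
Bounding each term by $1$ gives $|A_\fr|\leq\prod_{\fp\mid\fr}\sigma_\fp(\nu)\ll X^\eps$, and \eqref{eq:product} follows. Finally $|c_\fs(\nu)|\leq\N(\fs,\nu)$. Summing separately over the $O(X^\eps)$ possible values of $(\fs,\nu)$ gives \eqref{eq:tail}.
\end{proof}

We can now define the coefficients of Theorem \ref{thm:formula}:
\begin{equation}\label{eq:D}
 D_\nu(\rho,\rho')=\frac{\fS(\chi,\chi';\nu)}{\fS(\nu)}\cdot\frac{(W_{1,\rho}*W_{2,\rho'})(\nu/y)}{I(\nu)}.
\end{equation}
Both factors have modulus at most $1$, and both equal $1$ when $\rho=\rho'=\rho_0$.

\begin{lemma}\label{lem:complete}
We have
\[
 \int_{\fM(P_1)}S_{1,\rho}S_{2,\rho'}\,e(-\nu\alpha)\,d\alpha
 =X^{\beta+\beta'-1}\bigl(\fS(\nu)I(\nu)D_\nu(\rho,\rho')+O(X^{-1/7+\eps})\bigr).
\]
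\end{lemma}

\begin{proof}
The left side is
\[
 X^{\beta+\beta'-1}\sum_\fs A_{\fr\fs}\int_{H(\eta)\leq P_1/\N(\fr\fs)}\widehat W_{1,\rho}(\eta)\widehat W_{2,\rho'}(\eta)e(-\eta\nu/y)\,d\eta.
\]
By Plancherel's theorem each integral is $O(1)$, so the terms with $\N\fs>X^{1/7}$ are controlled by \eqref{eq:tail}. For the other terms $\N(\fr\fs)C_\infty(\chi)\leq X^{3/7}$. Outside the range of integration we then have $H(\eta)>X^{0.02}C_\infty(\chi)$, and hence $1+|\eta_v|>X^{0.02/n}T_v(\chi)$ for some $v$. By Lemma \ref{lem:phase} we may extend the integral to $K_\infty$ with error $O(X^{-A})$. The complete integral is $(W_{1,\rho}*W_{2,\rho'})(\nu/y)$, and \eqref{eq:tail} completes the sum over $\fs$.
\end{proof}

\subsection{Properties of the completed singular series}

The next lemma plays the part of Pintz's estimates for the generalized singular series in \cite{PintzI}.

\begin{lemma}\label{lem:local}
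Let $\fr_\nu=\fr/(\fr,\nu)$, and let $T$ be the largest of the numbers $T_v(\chi)$, $T_v(\chi')$. Then $D_\nu(\rho,\rho')=0$ unless $\ff_{\chi\chi'}\mid\fr_\nu$. In all cases
\[
 D_\nu(\rho,\rho')\ll\N\fr^{\eps}\,\N\fr_\nu^{-1/2}\,T^{-1/3}.
\]
In particular $D_\nu(\rho,\rho_0)$ and $D_\nu(\rho_0,\rho)$ are $O(\N\ff_\chi^{-1/3})$.
\end{lemma}

\begin{proof}
Fix $\gamma$ with denominator $\fr$. The others are the $a\gamma$ with $a\in(\OO/\fr)^\times$, and $G_\chi(a\gamma)=\bar\chi_f(a)G_\chi(\gamma)$. Hence
\[
 A_\fr=\varphi(\fr)G_\chi(\gamma)G_{\chi'}(\gamma)\overline{G_{\chi\chi'}(\nu\gamma)}.
\]
The denominator of $\nu\gamma$ is $\fr_\nu$. This proves the vanishing, and \eqref{eq:gauss} gives $A_\fr\ll\N\fr^\eps\N\fr_\nu^{-1/2}$. Since $\nu$ is even, $\prod_{\fp\mid\fr}\sigma_\fp(\nu)\gg1$. So the first factor of \eqref{eq:D} obeys the same bound.

The second factor is a product over $v\mid\infty$. We may assume that $T$ is large. Take the place where $T$ is attained and put $u=(\nu/y)_v$. The gradient of the phase has modulus
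\[
 \frac{|\tau_vu-(\tau_v+\tau_v')x|}{|x(u-x)|},
\]
and the second derivatives are $O(T)$. One coefficient of the linear polynomial in the numerator is $\gg T$. Hence, on the support, the gradient is $\gg T^{2/3}$ outside a ball of radius $T^{-1/3}$. Remove this ball with a smooth cutoff and integrate by parts once. Both parts are $O(T^{-1/3})$.

If one character is trivial and $D_\nu\neq0$, then $\fr_\nu=\fr$. This gives the last assertion.
\end{proof}

\section{Properties of the zeros near one}

In this section $\cA$ is admissible. Terms $o(1)$ tend to zero as $X\to\infty$ with $\omega$ fixed, and the constants in $O(\omega)$ do not depend on $\omega$. Call $\cA$ \emph{narrow} if $C(\chi\bar\chi')\leq Q^{2\omega}$ for all $\rho,\rho'\in\cA$. The parameter $\vartheta$ may always be taken to be $1$, and may be taken to be $0$ if $\cA$ is narrow. In both cases $C(\chi\bar\chi')\leq Q^{\vartheta+2\omega}$.

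\subsection{A log-free density estimate}

The method is that of Selberg, Jutila \cite{Jutila} and Graham \cite{Graham}; compare \cite[Lemma 11.1]{HB}.

\begin{lemma}\label{lem:logfree}
We have
\begin{equation}\label{eq:13}
 \sum_{\rho\in\cA}\frac{2\lambda}{2+\lambda}e^{-5\lambda}\leq13+O(\omega),
\end{equation}
and, if $\cA$ is narrow,
\begin{equation}\label{eq:70}
 \sum_{\rho\in\cA}\frac{2\lambda}{2+\lambda}e^{-2\lambda}\leq70+O(\omega).
\end{equation}
\end{lemma}

\begin{proof}
Let $(\vartheta,c_1,c_2)$ be $(1,\frac13,\frac12)$ or $(0,\frac1{10},\frac15)$, and put $\ell=\frac12(1+\vartheta)+3c_1+c_2$. Both assertions read
\[
 \Xi:=\sum_{\rho\in\cA}\frac{2\lambda}{2+\lambda}e^{-2\ell\lambda}\leq\frac{2B}{c_1}+O(\omega),\qquad
 B=\frac12+\frac{c_1+1/2}{c_2}.
\]
There are $O(\LL^3)$ zeros with $\chi=\N^{it}$ and $|t|\leq\LL^2$. By \eqref{eq:zerofree} they have $\lambda\gg\LL/\log\LL$, so we may discard them.

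Write $u=u(\fa)=\log\N\fa/\LL$, and put
\[
 u_1=\tfrac12\vartheta+2c_1+100\omega,\qquad u_2=\ell-c_1-\tfrac12-100\omega.
\]
Thus $u_2-u_1=c_2-200\omega$. By smoothing a linear function we find a smooth $g$ with $0\leq g\leq1$, equal to $1$ on $[0,u_1]$ and to $0$ on $[u_2,\infty)$, such that
\[
 \int_0^\ell(\ell-u)g'(u)^2\,du=B+O(\omega).
\]
Let $\theta_\fb$ be Selberg's weights supported on $\N\fb\leq Q^{c_1}$. They satisfy $\theta_1=1$, $|\theta_\fb|\leq1$ and
\begin{equation}\label{eq:selberg}
 \sum_{\fb,\fb'}\frac{\theta_\fb\theta_{\fb'}}{\N[\fb,\fb']}
 =\Bigl(\sum_{\N\fb\leq Q^{c_1}}\frac{\mu(\fb)^2}{\varphi(\fb)}\Bigr)^{-1}\leq\frac{1+o(1)}{\kappa_Kc_1\LL}.
\end{equation}
Put $\Psi(\fa)=\sum_{\fb\mid\fa}\mu(\fb)g(u(\fb))$ and $\Theta(\fa)=\sum_{\fb\mid\fa}\theta_\fb$.

\emph{The mean square of $\Psi$.} We claim that
\begin{equation}\label{eq:graham}
 \sum_{0<u(\fa)\leq\ell}\frac{\Psi(\fa)^2}{\N\fa}=B+O(\omega).
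\end{equation}
We use the Fourier method of \cite[Appendix D]{GT}. For $u\geq0$ write $g(u)=\int_{\Re z=1}\tilde g(z)e^{-zu}\,|dz|$, with $\tilde g$ rapidly decreasing. For fixed $\sigma>0$, the series $\sum_\fa\Psi(\fa)^2\N\fa^{-1-\sigma/\LL}$ is the integral against $\tilde g(z)\tilde g(z')$ of
\[
 \prod_\fp\Bigl(1+\frac{(1-\N\fp^{-z/\LL})(1-\N\fp^{-z'/\LL})}{\N\fp^{1+\sigma/\LL}-1}\Bigr).
\]
Since $|1-\N\fp^{-z/\LL}|\leq\min(2,|z|u(\fp))$, Mertens' estimates bound this product by $O_\sigma((|z|+|z'|)^{O(1)})$. For fixed $z,z'$, comparison with a quotient of four values of $\zeta_K$ shows that it tends to
\[
 \frac{(\sigma+z)(\sigma+z')}{\sigma(\sigma+z+z')}=1+\frac{zz'}{\sigma(\sigma+z+z')}.
\]
By dominated convergence, the series without its first term tends to $\sigma^{-1}\int_0^\infty e^{-\sigma u}g'(u)^2\,du$. This is the Laplace transform of the measure $(\int_0^ug'^2)\,du$. The continuity theorem for Laplace transforms \cite[XIII.1]{Feller} now gives \eqref{eq:graham}.

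\emph{Detecting a zero.} We have $\sum\Psi\Theta\chi(\fa)\N\fa^{-s}=L(s,\chi)M(s)$, where the Dirichlet polynomial $M$ is $O(Q^{u_2+c_1})$ for $\Re s\geq0$. With $Y=Q^{\ell-2\omega}$,
\[
 \sum_\fa\frac{\Psi\Theta\chi(\fa)}{\N\fa^\beta}e^{-\N\fa/Y}=\frac1{2\pi i}\int_{(2)}L(\beta+s,\chi)M(\beta+s)\Gamma(s)Y^s\,ds.
\]
Move the line to $\Re s=-1+\omega$. There is no pole at $s=0$. If $\chi=\N^{it}$, the pole of $L$ contributes $o(1)$, because $|t|>\LL^2$. By \eqref{eq:convexity} the new integral is $O_\omega(Q^{-90\omega})$. Since $\Psi(\fa)=0$ for $0<u\leq u_1$, we get
\[
 \sum_{u_1<u(\fa)\leq\ell-\omega}\frac{\Psi\Theta\chi(\fa)e^{\lambda u}}{\N\fa}e^{-\N\fa/Y}=-1+o(1).
\]
Put $c_\rho=2\lambda(2+\lambda)^{-1}e^{-\ell\lambda}$. Multiply by $c_\rho e^{-\ell\lambda}$ and sum over $\rho$. Cauchy's inequality and \eqref{eq:graham} give
\begin{equation}\label{eq:cauchy}
 \Xi^2\leq(B+O(\omega))\sum_\fa\frac{\Theta(\fa)^2k(u)}{\N\fa}\Bigl|\sum_\rho c_\rho\chi(\fa)e^{-\lambda(\ell-u)}\Bigr|^2,
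\end{equation}
where $k$ is smooth, $0\leq k\leq1$, $k=1$ on $[u_1,\ell-\omega]$, and $k=0$ outside $[u_1-\omega,\ell]$.

\emph{The quadratic form.} Expand the square by \eqref{eq:positive}. For $\psi=\chi\bar\chi'$,
\[
 \sum_\fa\frac{\Theta(\fa)^2\psi(\fa)}{\N\fa^{1+s}}=L(1+s,\psi)\sum_{\fb,\fb'}\frac{\theta_\fb\theta_{\fb'}\psi([\fb,\fb'])}{\N[\fb,\fb']^{1+s}}.
\]
Apply Mellin inversion to the weight $k(u)e^{-(\lambda+\lambda')(\ell-u)}$ and move to $\Re s=-1$. By \eqref{eq:convexity} the new integral is
\[
 \ll_\omega\LL\,Q^{\vartheta/2+2\omega}Q^{2c_1}Q^{-u_1+\omega}\ll_\omega Q^{-90\omega}.
\]
This is $o(1)$ after summation over the pairs. There is a pole only if $\psi=\N^{it}$. So divide $\cA$ into classes of twists, and within a class write $\chi=\chi^*\N^{it_\rho}$ with $\chi^*$ fixed. By \eqref{eq:selberg}, the residues belonging to one class add up to at most $(1+o(1))/c_1$ times
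\[
 \int k(u)\Bigl|\sum_\rho c_\rho e^{-\lambda|\ell-u|}Q^{it_\rho u}\Bigr|^2du.
\]
Replace $k$ by $1$ on all of $\R$ and use $2c_\rho c_{\rho'}\leq c_\rho^2+c_{\rho'}^2$. The integral is then at most
\[
 2\sum_\rho c_\rho^2\sum_{\rho'}\Re\frac1{\lambda+\lambda'+i(t_\rho-t_{\rho'})\LL}.
\]
The inner sum is at most $\LL^{-1}\sum_z\Re(s-z)^{-1}$, where $s=1+\lambda/\LL$ and $z$ runs over the nontrivial complex zeros of $L(\cdot,\chi)$. By Hadamard's formula, this is at most
\[
 \frac1\LL\Bigl(-\frac{\zeta_K'}{\zeta_K}(s)+\frac12\log C(\chi)+O(1)\Bigr)\leq\frac1\lambda+\frac12+O(\omega).
\]
(If $\chi=\N^{it}$, the polar terms are $O(1)$, again because $|t|>\LL^2$.) Hence the sum in \eqref{eq:cauchy} is at most $(2/c_1+O(\omega))\Xi+o(1)$, which proves the lemma.
\end{proof}

\subsection{Repulsion between zeros}

For $a\in\{2,4\}$ put
\[
 F_a(z)=\int_0^a(1-u/a)e^{-zu}\,du.
\]
In the next lemma zeros are complex numbers, in the usual sense. The constant $1/4$ comes from the weight $1/\cosh$ of Odlyzko and Poitou \cite{Poitou}.

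\begin{lemma}\label{lem:weil}
Let $a\in\{2,4\}$, $0\leq\lambda_0\leq\omega\LL$ and $b=1-\lambda_0/\LL$. There is a finite positive measure $\mathsf m$ on the id\`ele class group with the following property. Let $C(\chi)\leq Q^2$. Let $\mathcal S$ be a multiset of $O(1)$ zeros of $L(s,\chi)$ in $\Re s\geq3/4$, containing all those with $\Re s>b$ and $|\Im s|\leq Q^{5\omega}$. Then
\[
 \Re\int\chi\,d\mathsf m\leq\frac{\log C(\chi)}{4\LL}+\mathbf 1_{\chi=\N^{it}}\Re F_a(-\lambda_0-it\LL)-\sum_{s\in\mathcal S}\Re F_a((b-s)\LL)+o(1).
\]
\end{lemma}

\begin{proof}
Put
\[
 f(x)=\frac{\max(0,1-|x|/(a\LL))}{\cosh((b-1/2)x)},\qquad\Phi(s)=\int_\R f(x)e^{(s-1/2)x}\,dx.
\]
By the remark before \eqref{eq:positive}, there is a positive measure $\mathsf m$ with
\[
 \int\chi\,d\mathsf m=\frac1{2\LL}\sum_\fa\frac{\Lambda(\fa)\chi(\fa)}{\N\fa^{1/2}}f(\log\N\fa)
\]
for every $\chi$. Weil's explicit formula \cite[Chapter XVII]{Lang} and Stirling's formula give
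\[
 4\LL\,\Re\int\chi\,d\mathsf m=\sum_{\text{poles}}\Phi-\sum_{\text{zeros}}\Phi
 +\frac1{2\pi}\int_\R\Phi(\tfrac12+it)\bigl(\log C(\chi\N^{-it})+O(1)\bigr)\,dt,
\]
where the poles and zeros are those of the completed $L$-function.

On the lines $\Re s=b$ and $\Re s=1-b$, $\Re\Phi$ is a Fej\'er kernel. By the maximum principle $\Re\Phi\geq0$ between these lines. In particular $\Phi(\frac12+it)/2\pi$ is a probability density. It is $O((1+t^2)^{-1})$, so the last term is at most $\log C(\chi)+O(1)$.

The zeros and poles are symmetric under $s\mapsto1-\bar s$, and so is $\Re\Phi$. For $3/4\leq\Re s\leq1$, the expansion $1/\cosh x=2e^{-x}+O(e^{-3x})$ for $x\geq0$ gives
\[
 \Phi(s)=2\LL F_a((b-s)\LL)+O(1).
\]
So the poles, the members of $\mathcal S$ and their reflections give the stated terms. Every other zero either lies between the two lines, and may be dropped, or has $|\Im s|>Q^{5\omega}$. Two integrations by parts give $\Phi(s)\ll\LL Q^{4\omega}|\Im s|^{-2}$ in the critical strip, so the latter zeros contribute $o(1)$.
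\end{proof}

We now take $a=4$ and write
\[
 p(z)=\tfrac12F_4(z)=\frac{e^{-4z}-1+4z}{8z^2}.
\]
On $[0,\infty)$ this function decreases from $1$ to $0$.

\begin{lemma}\label{lem:kernel}
For $\lambda\geq0$ and real $\mu$ we have $\Re p(\lambda+i\mu)\geq p(\lambda)\Re p(i\mu)\geq0$.
\end{lemma}

\begin{proof}
The function $x-3\sin x/(2+\cos x)$ is increasing, so $3\sin x\leq x(2+\cos x)$ for $x\geq0$. This inequality also says that $(x-\sin x)/x^3$ is decreasing. Using both forms, we get for $t>0$ and $0\leq r\leq1$
\[
 \int_0^r(1-\cos ts)\,ds\geq r^3\Bigl(1-\frac{\sin t}t\Bigr)\geq(1-\cos t)\int_0^rs^2\,ds.
\]
Let $f(s)=(1-s)e^{-4\lambda s}$. On $[0,1]$, $f''$ is nonnegative and decreasing, so it is a positive mixture of indicators of intervals $[0,r]$. Integration by parts now gives
\begin{align*}
 t^2\int_0^1f(s)\cos ts\,ds&=\int_0^1f''(s)(1-\cos ts)\,ds-f'(1)(1-\cos t)\\
 &\geq(1-\cos t)\Bigl(\int_0^1f''(s)s^2\,ds-f'(1)\Bigr)=2(1-\cos t)\int_0^1f(s)\,ds.
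\end{align*}
With $t=4|\mu|$ we have $\Re p(i\mu)=2(1-\cos t)/t^2$, and the claim follows.
\end{proof}

The following is a form of the density estimate of Heath-Brown \cite[Lemma 12.1]{HB}. As in Pintz's version \cite{PintzII}, several zeros may belong to one $L$-function.

\begin{lemma}\label{lem:few}
For any $J$ members $\rho_1,\dots,\rho_J$ of $\cA$,
\[
 \sum_{j=1}^Jp(\lambda_j)\leq\frac J8+\sqrt{V_J}+O_J(\omega),\qquad V_J=J+\frac{\vartheta J(J-1)}8.
\]
\end{lemma}

\begin{proof}
We use induction on $J$, the case $J=0$ being empty. Let $\lambda_J$ be the largest of the $\lambda_j$. Since $\sqrt{V_J}-\sqrt{V_{J-1}}\geq1/(2\sqrt{V_J})$, we may assume that $p(\lambda_J)\geq1/(2\sqrt{V_J})$. Then all $\lambda_j\ll_J1$. A member of $\cA$ with $\chi=\N^{it}$ has $\lambda\gg1/\omega$ by \eqref{eq:zerofree}, so we may assume that no $\chi_j$ has this form.

For $j\neq k$ put $\kappa_{jk}=\Re p(it\LL)\geq0$ if $\chi_j\bar\chi_k=\N^{it}$, and $\kappa_{jk}=0$ otherwise. Let $M=\sum_{j\neq k}\kappa_{jk}$. In the first case $\beta_k+it$ is a zero of $L(s,\chi_j)$. Apply Lemma \ref{lem:weil} with $a=4$ and $\lambda_0=0$, and write $\mathbf E=\frac12\int\cdot\,d\mathsf m$. With Lemma \ref{lem:kernel} we obtain
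\begin{gather*}
 \mathbf E1\leq1+o(1),\qquad\Re\mathbf E\chi_j\bar\chi_k\leq\frac\vartheta8+\kappa_{jk}+O(\omega),\\
 -\Re\mathbf E\chi_j\geq p(\lambda_j)+p(\lambda_J)\sum_{k\neq j}\kappa_{jk}-\frac18-O(\omega).
\end{gather*}
Cauchy's inequality $|\mathbf E\sum\chi_j|^2\leq\mathbf E1\cdot\mathbf E|\sum\chi_j|^2$ now gives
\[
 \sum_jp(\lambda_j)+Mp(\lambda_J)-\frac J8\leq\sqrt{V_J+M}+O_J(\omega)\leq\sqrt{V_J}+\frac M{2\sqrt{V_J}}+O_J(\omega).
\]
The terms in $M$ may be removed by our assumption on $p(\lambda_J)$.
\end{proof}

Our last lemma is a Deuring--Heilbronn estimate. Following \cite{HB}, we work on the line through the second zero. No lower bound for $\lambda_1$ is needed.

\begin{lemma}\label{lem:DH}
Let $\rho_1\in\cA$ have a character $\chi_1$ of order $2$, and let $\rho=(\chi,\beta)$ be any other member. Then
\[
 \lambda_1\int_0^2u(1-u/2)e^{\lambda u}\,du\geq\frac14-O(\omega).
\]
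\end{lemma}

\begin{proof}
For an integer $k\geq0$ let $\mathcal F_k$ consist of the characters $\psi\N^{it}$ with $\psi\in\{1,\chi_1,\chi,\chi\chi_1\}$ and $|t|\leq kQ^{5\omega}$. Let $\lambda^{(k)}$ be the least value of $(1-\beta')\LL$ over all zeros $(\chi',\beta')$ with $\chi'\in\mathcal F_k$, one copy of $\rho_1$ being omitted. This sequence is nonincreasing and lies in $(0,\lambda]\subset(0,\omega\LL]$. So $\lambda^{(k)}-\lambda^{(k+1)}\leq1/\LL$ for some $k\leq\LL^2$. Let $(\chi',\beta')$ attain $\lambda^{(k)}$. We apply Lemma \ref{lem:weil}, with $a=2$ and $\lambda_0=\lambda^{(k+1)}$, to the four terms of
\begin{equation}\label{eq:four}
 0\leq\Re\int(1+\chi_1)(1+\chi')\,d\mathsf m.
\end{equation}
The four characters lie in $\mathcal F_k$ and have $C\leq Q^{1+O(\omega)}$. Those of the form $\N^{it}$ have $C\leq Q^{O(\omega)}$. Their $L$-functions have no zeros with $\Re s>b$ and $|\Im s|\leq Q^{5\omega}$, except possibly for translates of $\beta_1$. Put
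\[
 \Delta=F_2(-\lambda_0)-F_2(\lambda_1-\lambda_0)=\int_0^2(1-u/2)e^{\lambda_0u}(1-e^{-\lambda_1u})\,du.
\]
The terms $1$ and $\chi_1$ contribute at most $\Delta+\frac14+O(\omega)$ to \eqref{eq:four}. The zero $\beta'$ contributes $-F_2(0)+o(1)=-1+o(1)$.

If neither $\chi'$ nor $\chi'\chi_1$ has the form $\N^{it}$, their conductors contribute at most $\frac12+O(\omega)$, and \eqref{eq:four} gives $0\leq\Delta-\frac14+O(\omega)$. Otherwise these two characters are $\N^{it}$ and $\chi_1\N^{it}$. Their conductors then contribute at most $\frac14+O(\omega)$, while the pole $1+it$ and the zero $\beta_1+it$ together contribute at most $\Delta$. This gives $0\leq2\Delta-\frac12+O(\omega)$. In both cases $\Delta\geq\frac14-O(\omega)$. It remains to use $\lambda_0\leq\lambda$ and $1-e^{-\lambda_1u}\leq\lambda_1u$.
\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
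Lemma \ref{lem:crude} with $Y=X^{1/7}$ gives $|\cZ|\ll X^{6\delta/7+\eps}$ and
\[
 \sum_{C(\chi)\leq X^{1/7}}X^{\beta-1}\ll X^\eps,\qquad
 \sum_{\substack{C(\chi)\leq X^{1/7}\\ \beta\leq1-\delta}}X^{\beta-1}\ll X^{-\delta/7+\eps}.
\]
Put $S^\sharp=c_K\sum_{\rho\in\cZ\cup\{\rho_0\}}\epsilon_\rho S_\rho$ on $\fM(P_1)$, and $S^\sharp=0$ elsewhere. By Parseval's identity and \eqref{eq:L2}, both $S$ and $S^\sharp$ have $L^2$ norm $O(X^{1/2+\eps})$. By Lemma \ref{lem:explicit} and \eqref{eq:L2}, the norm of $S-S^\sharp$ on $\fM(P)$ is $O(X^{1/2-\delta/7+\eps})$. Hence
\[
 \int_{\fM(P)}|S_1S_2-S_1^\sharp S_2^\sharp|\,d\alpha\ll X^{1-\delta/7+\eps}.
\]
Off $\fM(P)$, both $S$ and $S^\sharp$ are $O(X^{1+\eps}P^{-1/2})$, by Lemma \ref{lem:minor} and \eqref{eq:sup}. So by Bessel's inequality
\[
 \sum_\nu\Bigl|\int_{\mathbb T\setminus\fM(P)}(S_1S_2-S_1^\sharp S_2^\sharp)e(-\nu\alpha)\,d\alpha\Bigr|^2\ll\frac{X^{3+\eps}}P.
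\]
The integral therefore exceeds $X^{1-\delta}$ in modulus for $O(X^{0.86+2\delta+\eps})=O(X^{7/8})$ values of $\nu$. For the others,
\[
 R(\nu)=\int_{\fM(P_1)}S_1^\sharp S_2^\sharp\,e(-\nu\alpha)\,d\alpha+O(X^{1-\delta/8}).
\]
Expanding the product and applying Lemma \ref{lem:complete} gives \eqref{eq:formula}.
\end{proof}

In the next two proofs we use the following observation. For fixed $\rho\in\cA$, the $\rho'\in\cA$ with $C(\chi\chi')\leq Q^\omega$ form a narrow multiset, because $C(\chi'\bar\chi'')\leq C(\chi\chi')C(\chi\chi'')$.

\begin{proof}[Proof of Theorem \ref{thm:siegel}]
By Lemma \ref{lem:few}, any two members satisfy $p(\lambda)+p(\lambda')\leq7/4+O(\omega)$. Since $p(0.1)>0.879$, only one member $\rho_1$ has $\lambda<1/10$. As $\cA$ is stable under conjugation, $\chi_1$ is real. By \eqref{eq:zerofree} it has order $2$.

Put $z=10\lambda_1<1$. Since $\int_0^2u(1-u/2)e^u\,du=2$, Lemma \ref{lem:DH} gives $z\max(1,e^{2(\lambda-1)})>1$ for every other member. Thus $\lambda>1$ and $e^{-2(\lambda-1)}\leq z$. By \eqref{eq:13}, the sum of $e^{-8\lambda}$ over these members is at most
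\[
 (13+O(\omega))\cdot\tfrac32e^{-3}z^{3/2}\leq z.
\]
By \eqref{eq:70}, the sum over a narrow part of them is at most
\[
 (70+O(\omega))\cdot\tfrac32e^{-6}z^3\leq0.27z^3.
\]
Therefore
\[
 \Sigma(\cA)\leq e^{-1.6z}+0.54e^{-0.8z}z^3+0.27z^4\leq1-0.79z+0.25z+0.27z\leq1-2\lambda_1.
\]
Finally $(2+\lambda)e^{-3\lambda}\ll e^{-2\lambda}\ll\lambda_1$ for $\rho\neq\rho_1$, so \eqref{eq:13} also gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
The second assertion is immediate from \eqref{eq:13}. The same estimate shows that $O(1)$ members have $\lambda\leq2$, so Lemma \ref{lem:few} applies to them with error $O(\omega)$. As in \cite{ZhaoG}, we split $x=e^{-8\lambda}$ as
\[
 x=r+t,\qquad t=\min(x,e^{-16/3}).
\]
We need the following values, together with $p(0.1)<0.88$ and $e^{-16/3}>0.0048$.
\[
\renewcommand{\arraystretch}{1.15}\setlength{\arraycolsep}{3pt}
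\begin{array}{c|ccccccccc}
 \lambda&0.1&0.2&0.5&2/3&3/4&7/8&1&5/4&2\\ \hline
 p\geq&.879&.779&.567&.488&.455&.413&.377&.320&.218\\
 x\leq&.4494&.2019&.01832&.00483&.00248&.00092&.00034&.00005&
\end{array}
\]

\emph{The sums of $r$.} The formula $p=\frac12\int_0^4(1-u/4)x^{u/8}\,du$ shows that $p$ is a concave increasing function of $x$. So $r$ is a convex nondecreasing function of $p$. It follows that, for $p\leq p(0.1)$,
\begin{equation}\label{eq:majorant}
 r\leq0.18(p-0.488)_++0.7(p-0.567)_++1.62(p-0.779)_+.
\end{equation}
Indeed, it is enough to check this at $p=0.488$, $0.567$, $0.779$ and $p(0.1)$. There the right side is at least $0$, $0.0142$, $0.2007$, $0.4507$, and by the table the left side is at most $0$, $0.0136$, $0.1971$, $0.4446$.

If $J$ members have $p>c$, Lemma \ref{lem:few} gives
\[
 \sum(p-c)_+\leq\sqrt{V_J}-(c-\tfrac18)J+O(\omega).
\]
Up to $O(\omega)$, this yields the following upper bounds for $\sum(p-c)_+$.
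\[
\begin{array}{c|ccc}
 c&0.488&0.567&0.779\\ \hline
 \vartheta=1&1&0.616&0.192\\
 \vartheta=0&0.689&0.531&0.107
\end{array}
\]
The first column follows from $J(J+7)/8\leq(0.363J+1)^2$ and $\sqrt J-0.363J\leq0.689$. For the other columns we use $p<0.88$ when $J=1$. For $J\geq2$ the bound is concave in $J$ and is smaller at $J=3$ than at $J=2$, so its maximum is at $J=2$. By \eqref{eq:majorant}, the sum of $r$ is at most $0.923$ over $\cA$, and at most $0.67$ over a narrow part.

\emph{The sums of $t$.} The function $t(2+\lambda)e^{5\lambda}/(2\lambda)$ is convex on $[0.1,2/3]$ and decreasing afterwards. Its maximum for $\lambda\geq0.1$ is $2e^{-2}$, attained at $2/3$. So by \eqref{eq:13} the sum of $t$ over $\cA$ is at most $3.52$.

If a narrow part has $J\geq1$ members with $p\geq c$, where $c\geq0.218$, then Lemma \ref{lem:few} gives $c\leq\frac18+J^{-1/2}+O(\omega)$. By the table, it has at most $9$, $12$, $15$, $26$, $115$ members with $\lambda\leq\frac34$, $\frac78$, $1$, $\frac54$, $2$ respectively. We treat $\lambda>2$ by \eqref{eq:70}. The sum of $t$ over a narrow part is thus at most
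\[
 9(.00483)+3(.00248)+3(.00092)+11(.00034)+89(.00005)+71e^{-12}<0.063.
\]

Now expand $xx'=rr'+rt'+tr'+tt'$ in $\Sigma(\cA)$. By symmetry,
\[
 \Sigma(\cA)\leq0.923\cdot0.67+(2\cdot0.923+3.52)\cdot0.063<0.96.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the unit theorem, the principal ideals with norm in a dyadic interval have generators in $O(1)$ sets $\cB$. Proper prime powers contribute $O(X^{1/2+\eps})$ to $R(\nu)$. So it suffices to show that $R(\nu)\gg X^{3/4}$ for all but $O(X^{7/8})$ even $\nu\in\cB$.

Fix a small $\omega$, put $\delta=\omega/(300n)$, and remove the exceptions of Theorem \ref{thm:formula}. Remove also every $\nu$ for which
\[
 \N\bigl([\ff_\chi,\ff_{\chi'}],\nu\bigr)>X^{1/8+3\delta}\quad\text{for some }\rho,\rho'\in\cZ.
\]
There are $O(X^{2\delta+\eps})$ possibilities for this common divisor, and each divides $O(X^{7/8-3\delta})$ elements of $\cB$. So we have removed $O(X^{7/8})$ elements in all.

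Fix a remaining $\nu$. Let $\cA$ consist of the $\rho\in\cZ$ with
\[
 \N\bigl(\ff_\chi/(\ff_\chi,\nu)\bigr)\leq X^{10\delta},\qquad\max_vT_v(\chi)\leq X^{10\delta}.
\]
For $\rho,\rho'\in\cA$, both $C(\chi)$ and $C(\chi\bar\chi')$ are at most
\[
 X^{1/8+23\delta}(2X^{10\delta})^n\leq Q^{1+\omega}.
\]
Hence $\cA$ is admissible. It is also stable under conjugation. Put $h=\min(1,\min_\cA\lambda)$, with $h=1$ if $\cA$ is empty. Theorems \ref{thm:siegel} and \ref{thm:regular} give
\begin{equation}\label{eq:both}
 \Sigma(\cA)\leq1-\frac h{25},\qquad\sum_{\rho\in\cA}\lambda e^{-8\lambda}\ll h.
\end{equation}

By Lemma \ref{lem:local}, $D_\nu(\rho,\rho')\ll X^{-3\delta}$ unless $\N\fr_\nu\leq X^{10\delta}$, $T\leq X^{10\delta}$ and $\ff_{\chi\chi'}\mid\fr_\nu$. These conditions imply that $\rho,\rho'\in\cA\cup\{\rho_0\}$ and $C(\chi\chi')\leq Q^\omega$. All other pairs contribute $O(X^{-\delta})$ to \eqref{eq:formula}. The remaining pairs of two zeros contribute at most $\Sigma(\cA)$ in modulus.

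Consider a remaining pair formed by $\rho_0$ and a zero $\rho\in\cA$, so that $C(\chi)\leq Q^\omega$. If $\chi$ does not have order $2$, then $\lambda\gg1/\omega$ by \eqref{eq:zerofree}, and so $|D_\nu|\leq1\ll\omega\lambda$. If $\chi$ has order $2$, then Lemma \ref{lem:local} and \eqref{eq:zerofree} give
\[
 D_\nu\ll\N\ff_\chi^{-1/3}\ll1-\beta=\lambda/\LL\leq\omega\lambda.
\]
By \eqref{eq:both} these pairs contribute $O(\omega h)$, with a constant independent of $\omega$. For $\omega$ small enough we conclude that
\[
 \frac{R(\nu)}{c_K^2X\fS(\nu)I(\nu)}\geq\frac h{50}-O(X^{-\delta/8}).
\]
Finally $h\gg X^{-\delta/10}$ by \eqref{eq:zerofree}. Hence $R(\nu)\gg X^{1-\delta/10}$, as required.
\end{proof}

\section{Concluding remark}

The only ineffective ingredient is the first case of \eqref{eq:zerofree}. It concerns quadratic characters, so the half-plane announced in \cite{Liu} would remove the need for it, and for Theorem \ref{thm:siegel}. That half-plane does not replace Theorem \ref{thm:regular}, since the members of $\cA$ may have infinite order. A zero-free half-plane for all Hecke characters of $K$ would make $\cZ$ empty for small $\delta$, and Theorem \ref{thm:formula} would then be an asymptotic formula with a power saving. The exponent $7/8$ is set by the numerical inequality in Theorem \ref{thm:regular}, and we have not tried to carry over the finer case analysis of \cite{PintzII,ZhaoG}.

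\end{document}
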